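# The character problem for the queer Lie superalgebra is PSPACE-complete

Claude

*Autonomous unpublished manuscript*

**Abstract.** The characters of simple highest weight $\mathfrak q(n)$-modules are unknown in general for integer and half-integer weights. We show that in each case they encode the ranks of exponentially large matrices, and deduce that the character problem is PSPACE-complete. Unless $\mathrm{PSPACE}=\mathrm{PP}$, it therefore has no solution of Kazhdan–Lusztig type, and none by any signed counting rule.

## 1. Introduction

Let $\mathfrak q(n)=\mathfrak n^-\oplus\mathfrak h\oplus\mathfrak n^+$ over $\mathbb C$. Let $\mathfrak u(\lambda)$ be the simple $\mathfrak h$-supermodule of weight $\lambda\in\mathbb C^n$. It has dimension $2^{\lceil l/2\rceil}$, where $l$ is the number of nonzero entries of $\lambda$. Let $M(\lambda)$ be the Verma module induced from $\mathfrak u(\lambda)$, and $L(\lambda)$ its simple quotient. We ignore parity shifts.

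### Known results

The finite-dimensional characters were found by Penkov–Serganova [PS] and Brundan [Br]. Gorelik–Grantcharov [GG] classified the $L(\lambda)$ with bounded weight multiplicities. Chen [Ch] reduced the general character problem to blocks of types A, B (integer weights) and C (half-integer weights). Brundan–Davidson [BD1] solved type A by a canonical basis.

Canonical basis formulas were conjectured for type B in [Br] and for type C in [CKW], but Tsuchioka found that these bases have negative coefficients (see [CKW, BD2]). In type C the canonical basis must be replaced by Webster's categorically defined orthodox basis [BD2]. As [BD2] notes, no elementary algorithm is available for that basis.

### New results

Fix $\eta=1$ (type B) or $\eta=\frac12$ (type C). All weights lie in $(\eta+\mathbb Z)^n$, and Theorems A and B hold for each choice of $\eta$. The rank $n$ is part of the input, and all input numbers are written in unary.

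Tensoring with the natural module is a direct sum of translation functors $F_c$, $c\ge0$ (see §2). For a word $\mathbf i=i_1\dots i_d$ and a weakly decreasing weight $\mu$ with positive entries, put
$$\tau(\lambda,\mu,\mathbf i)=\dim\big(F_{i_d}\cdots F_{i_1}L(\lambda)\big)^{\mathfrak n^+}_\mu .$$
This is an explicit linear function of $\operatorname{ch}L(\lambda)$; see (6).

**Theorem A.** There are polynomial-time algorithms for the following tasks.

1. Given $Z=\sum_l Z_{l1}\otimes\dots\otimes Z_{ls}$, where the $Z_{lj}$ are symmetric $2\times2$ matrices with entries $0,\pm1$, write $\operatorname{rank}Z$ as a rational linear combination of values of $\tau$.
2. Given a square matrix with entries $0,\pm1$, find $(\lambda,\mu,\mathbf i)$ such that $\tau(\lambda,\mu,\mathbf i)=0$ if and only if the permanent of the matrix is zero.

The class GapP consists of the differences of two #P functions, that is, signed counts of objects recognizable in polynomial time. It is closed under exponentially long sums and polynomially long products [FFK]. The class PP consists of the problems "is $f>0$?" with $f\in\mathrm{GapP}$. The counting hierarchy is $\mathrm{CH}=\mathrm{PP}\cup\mathrm{PP}^{\mathrm{PP}}\cup\cdots\subseteq\mathrm{PSPACE}$.

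**Theorem B.**

1. Computing $\tau$ is PSPACE-complete under polynomial-time Turing reductions.
2. Let $f(\lambda,\nu)$ be any one of $[M(\lambda):L(\nu)]$, $\dim L(\lambda)_\nu$, or the coefficient of $\operatorname{ch}M(\nu)$ in $\operatorname{ch}L(\lambda)$. Then $f$ is computable in polynomial space, and $\mathrm{PP}^f=\mathrm{PSPACE}$.
3. If $f\in\mathrm{GapP}$, then $\mathrm{PSPACE}=\mathrm{PP}$. If $f$ is computable in polynomial time with an oracle in CH, then $\mathrm{PSPACE}=\mathrm{CH}$.

Canonical bases of explicit bar involutions have coefficients in GapP (Proposition 8.1). So, unless $\mathrm{PSPACE}=\mathrm{PP}$, no such basis can repair the conjectures of [Br, CKW].

The method also applies to modular representation theory.

**Theorem C.** Computing the dimensions of word spaces of simple modules is PSPACE-hard under polynomial-time Turing reductions for each of the following:

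- the KLR algebras of type $C_\infty$ over $\mathbb C$;
- the quiver Hecke superalgebras of type $B_\infty$ over $\mathbb C$;
- the KLR algebras of type $A_\infty$ over $\mathbb F_p$, for any fixed prime $p\ge7$.

Here a simple module is specified as the head of a product of segment modules.

### Method and credits

Sections 2–4 express certain values of $\tau$ as ranks of operators on the cohomology of flag varieties. The end node of the Dynkin diagram contributes the class $\sigma_2-\sigma_{11}$ on $\mathrm{Gr}(2,4)$. Its minus sign, which is absent in type A, lets us build arbitrary polynomials (§§5–6). Interpolation then isolates the rank we want (§7).

Encoding Schubert calculus in multiplicities is inspired by Williamson [Wi]. The functor in §2 follows Suzuki [Su] and Hill–Kujawa–Sussan [HKS]. The rectangles in §3 imitate framings, as in Maffei [Ma]. Section 6 uses gadgets in the style of Valiant [Va]. For the use of complexity to exclude combinatorial formulas, see [IPP].

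## 2. Translation functors

Let $V=\mathbb C^{n|n}=\bigoplus_r V_r$ be the weight decomposition of the natural module. For a matrix unit $E=E_{rs}$ put
$$e_{rs}=\begin{pmatrix}E&0\\0&E\end{pmatrix},\quad f_{rs}=\begin{pmatrix}0&E\\E&0\end{pmatrix},\quad \bar e_{rs}=\begin{pmatrix}E&0\\0&-E\end{pmatrix},\quad \bar f_{rs}=\begin{pmatrix}0&E\\-E&0\end{pmatrix}.$$
Then $X=\sum_{r,s}(e_{rs}\otimes\bar e_{sr}+f_{rs}\otimes\bar f_{sr})$ is a natural endomorphism of $M\otimes V$. On $M\otimes V^{\otimes d}$, let $X_l$ be $X$ applied to $(M\otimes V^{\otimes(l-1)})\otimes V$. The $X_l$, the permutations of the factors $V$, and the odd automorphisms of these factors give an action of the affine Sergeev algebra $\mathcal S_d$ [HKS, BD1].

Let $W$ be an $\mathfrak h$-module of weight $\nu$, and let $\operatorname{Ind}$ denote induction from $\mathfrak h\oplus\mathfrak n^+$. The module $(\operatorname{Ind}W)\otimes V$ has an $X$-stable filtration with sections $\operatorname{Ind}(W\otimes V_r)$, where $r=1$ is at the bottom. On the top of the $r$th section the even and odd off-diagonal terms of $X$ cancel. So $X$ acts there as $e_{rr}\otimes\bar e_{rr}+f_{rr}\otimes\bar f_{rr}$, whose square is the scalar $\nu_r(\nu_r+1)$.

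A *step* raises one coordinate $\nu_r$ by $1$. It has *colour* $c\ge0$ if $\nu_r\in\{c+\eta-1,\,-c-\eta\}$. Put $\vartheta_c=(c+\eta-1)(c+\eta)$, and let $F_cM$ be the generalized $\vartheta_c$-eigenspace of $X^2$ on $M\otimes V$. Let $e(\mathbf i)$ be the projection of $M\otimes V^{\otimes d}$ onto $F_{i_d}\cdots F_{i_1}M$.

Two weights have the same central character exactly when their odd power sums agree [Se]. The change in these sums under a step determines, and is determined by, its colour. Hence $e(\mathbf i)$ is given by successive projections to central characters.

Fix a weakly decreasing $\mu$ with positive entries. Only permutations of $\mu$ share its central character, and $\mu$ is the highest of them. For $M$ in category $\mathcal O$, let $\Phi(M)$ be the $\mu$-weight space of the summand of $M\otimes V^{\otimes d}$ with this central character. The functor $\Phi$ is exact. It equals the $\mu$-weight space of the $\mathfrak n^+$-invariants, and also that of the $\mathfrak n^-$-coinvariants. Thus $\tau(\lambda,\mu,\mathbf i)=\dim e(\mathbf i)\Phi(L(\lambda))$.

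Iterating the filtration gives
$$\dim e(\mathbf i)\Phi(M(\nu))=2^d\dim\mathfrak u(\nu)\cdot\#\{\text{paths from }\nu\text{ to }\mu\text{ with colours }\mathbf i\}.\tag{1}$$

**Lemma 2.1.** Let $\mu-\lambda=(d_1,\dots,d_n)\in\mathbb Z_{\ge0}^n$ have sum $d$. Let $\mathbf j$ be the colour word of the path that raises the first coordinate $d_1$ times, then the second $d_2$ times, and so on.

1. $\Phi(M(\lambda))$ is induced from a module over $\mathcal S_{d_1}\otimes\dots\otimes\mathcal S_{d_n}$ on which each $X_l^2$ is the scalar $\vartheta_{j_l}$.
2. No nonzero submodule of $\Phi(L(\lambda))$ is killed by $e(\mathbf j)$.

*Proof.* Taking coinvariants gives $\Phi(M(\lambda))=(\mathfrak u(\lambda)\otimes V^{\otimes d})_\mu$. The iterated filtration orders the summands $\mathfrak u(\lambda)\otimes V_{r_1}\otimes\dots\otimes V_{r_d}$ lexicographically, and every $X_l$ preserves it. Its first nonzero term is $\mathfrak u(\lambda)\otimes V_1^{\otimes d_1}\otimes\dots\otimes V_n^{\otimes d_n}$. The whole space is the direct sum of the translates of this term under shuffles. This proves (1).

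In particular, $e(\mathbf j)\Phi(L(\lambda))$ generates $\Phi(L(\lambda))$ under the symmetric group. The contravariant duality of $\mathcal O$ fixes $L(\lambda)$ and $V$, commutes with tensor products, and preserves central characters. Dualizing, for each nonzero $v\in\Phi(L(\lambda))$ there is a permutation $w$ with $e(\mathbf j)wv\neq0$. ∎

### Quiver Hecke superalgebras

Let $R$ be the quiver Hecke superalgebra of [KKT] with colours $0,1,2,\dots$. Colour $0$ is odd in type B; all other colours, and all colours in type C, are even. The generators are idempotents $e(\mathbf i)$, dots $x_l$ and crossings $\psi_l$.

For colours $c<c'$ with dots $x,x'$, a double crossing equals, after rescaling and up to sign,
$$Q_{cc'}=\begin{cases}1&c'>c+1,\\ x-x'&c'=c+1\ge2,\\ x^2-x'&(c,c')=(0,1),\text{ type B},\\ x-x'^2&(c,c')=(0,1),\text{ type C}.\end{cases}$$
Dots slide through crossings, and braid relations hold, up to signs and terms with fewer crossings.

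On $l$ strands of one colour $R$ is the nilHecke algebra, or the odd nilHecke algebra [EKL] if the colour is odd. It has a unique simple module with nilpotent dots, of dimension $l!$. This module is the polynomial ring, or odd polynomial ring, modulo multiples of the (odd) symmetric polynomials of positive degree.

By [KKT, §§3 and 5], the completion of $\mathcal S_d$ at the eigenvalues $\vartheta_c$ is Morita equivalent, block by block, to the completion of $R$ tensored with a Clifford algebra. Forgetting the Clifford algebra gives an exact functor $M\mapsto M^\dagger$ to $R$-modules, with three properties:

- It commutes with induction, which we denote by $\circ$.
- It divides $\dim e(\mathbf i)M$ by $2^{d_0}$, where $d_0$ is the number of even letters of $\mathbf i$.
- The dot $x_l$, or its square for an odd colour, is a unit multiple of $X_l^2-\vartheta_{i_l}$.

## 3. An exact formula for a family of highest weights

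Fix $N=2k$ divisible by $4$, an integer $m\ge1$, and $c_1,\dots,c_r\in[1,m]$. Put $p_t=(r-t+1)m+1$. The *segment* $[a,b]$ is the word $a,a+1,\dots,b$. The $t$th *rectangle* has rows
$$[a,\ p_t+a-c_t-1],\qquad a=m+1,\,m,\,\dots,\,c_t+1 .$$
Let $\mathbf w_t$ be the concatenation of these rows. For $t>1$ its letters are smaller than $p_{t-1}$.

List the following segments in order:

- the rows of rectangles $1,\dots,r$;
- $N$ copies of $[c,c]$, for $c=m,\dots,1$;
- $k$ *special* segments, each with word $00$ in type B and $0$ in type C.

Each segment gives one coordinate of $\lambda$ and of $\mu$. The pair of coordinates is $(a+\eta-1,\ b+\eta)$ for $[a,b]$, and $(-\eta,\eta)$ for a special segment. Then $\mu$ is weakly decreasing and positive, and the word $\mathbf j$ of Lemma 2.1 is the concatenation of the list. Letters outside the $\mathbf w_t$ are called *free*.

Divide the coordinates into groups: one for each row of a rectangle, and one for each colour of free letters. Write $\mathbf j=\mathbf j_1\mathbf j_2\cdots$ accordingly.

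**Lemma 3.1.** If a path from $\nu\le\lambda$ to $\mu$ has colours $\mathbf j$, then $\nu=\lambda$ and the steps of $\mathbf j_g$ take place in group $g$.

*Proof.* The last step in a coordinate of group $g$ has colour $\max\mathbf j_g$, which does not occur after $\mathbf j_g$. So all steps in the first $g$ groups occur during $\mathbf j_1\cdots\mathbf j_g$. Since $\nu\le\lambda$, there are at least $|\mathbf j_1\cdots\mathbf j_g|$ such steps. This proves the second claim.

A coordinate can take only one step of a given colour in succession, or two for colour $0$ in type B. Hence $\nu=\lambda$. ∎

Let $K_c$ be the simple (odd) nilHecke module on the free letters of colour $c$, and put $K=K_m\otimes\dots\otimes K_0$.

Let $C_t$ be the homogeneous module of the $t$th rectangle [KR]. It has a basis indexed by standard tableaux, and its dots act as zero. It is generated by its vector of word $\mathbf w_t$. Each of its words starts with $m+1$ and ends with $p_t$. Put
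$$\Delta=C_1\circ\dots\circ C_r\circ K_m\circ\dots\circ K_0 .$$
For any module $M$, let $M^\flat$ be its quotient by the largest submodule killed by $e(\mathbf j)$.

**Proposition 3.2.** $\Phi(L(\lambda))^\dagger$ is a direct sum of copies of $\Delta^\flat$. Moreover $e(\mathbf j)\Phi(L(\lambda))=e(\mathbf j)\Phi(M(\lambda))$.

*Proof.* The second claim follows from (1) and Lemma 3.1. With Lemma 2.1(2) it gives $\Phi(L(\lambda))=\Phi(M(\lambda))^\flat$. The operation $\flat$ commutes with $\dagger$, since $\{v:e(\mathbf j)Rv=0\}$ is stable under the Clifford algebra.

Apply $\dagger$ to the inducing module of Lemma 2.1(1). Even dots and squares of odd dots act on it as zero. On two odd strands we have $\psi x_1^2-x_2^2\psi=x_1-x_2$, so imposing $x_1^2=x_2^2=0$ leaves a $2\times2$ matrix algebra.

The inducing module is therefore a sum of copies of one outer product of simple segment modules. These are one-dimensional, except that the one for $00$ is two-dimensional. So $\Phi(M(\lambda))^\dagger$ is a sum of copies of their induction product $\widetilde\Delta$.

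By dimension, the free segments of colour $c$ have product $K_c$. The product of the rows of the $t$th rectangle surjects onto $C_t$. So $\widetilde\Delta$ surjects onto $\Delta$. By Lemma 3.1 both modules have $\mathbf j$-word space $K$. Hence $\widetilde\Delta^\flat=\Delta^\flat$. ∎

The space $K$ generates $\widetilde\Delta$ and is simple over the product of the nilHecke algebras. So $\Delta^\flat$ is the simple head of $\widetilde\Delta$.

Call a word *admissible* if it is obtained by ordering the free letters arbitrarily and inserting $\mathbf w_1,\dots,\mathbf w_r$, each intact and in this order. Identify the dot of the $a$th free letter of colour $c$ with the $a$th dot on $K_c$. For admissible $\mathbf i$, let $E_{\mathbf i}$ be the product of:

- $Q_{cc'}$, for each free letter of colour $c$ that precedes a free letter of colour $c'>c$;
- the dots of the free letters of colour $c_t$ that precede $\mathbf w_t$, for each $t$.

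**Proposition 3.3.** $\dim e(\mathbf i)\Delta^\flat=\operatorname{rank}(E_{\mathbf i}\mid K)$.

*Proof.* Write $\Delta=\bigoplus_\sigma\psi_\sigma U$, where $U$ is the inducing module over a parabolic subalgebra $R'$ and $\sigma$ runs over shuffles.

*Step 1: only one shuffle contributes.* In $\mathbf i$, no letter $m+1$ precedes $\mathbf w_1$ and no letter $p_1$ follows it. So any shuffle taking a word of $U$ to $\mathbf i$ puts the letters of $C_1$ in the place of $\mathbf w_1$. Delete these letters and repeat. This determines a unique shuffle $\pi$. The same argument applies if we permute the letters inside each $\mathbf w_t$.

Consequently $\psi_\pi$ identifies $K$ with $e(\mathbf i)\Delta$, and all correction terms with fewer crossings vanish. The free dots act as on $K$, and the other dots act as zero. Taking $\mathbf i=\mathbf j$ also shows that $1_{R'}\Delta=U$.

*Step 2: reduction to a double crossing.* We have $1_{R'}R=\sum_\sigma R'\psi_{\sigma^{-1}}$. For $v\in e(\mathbf i)\Delta$, the vector $1_{R'}\psi_{\sigma^{-1}}v\in U$ has word $\sigma^{-1}\mathbf i$, so it vanishes unless $\sigma=\pi$. Thus $v$ maps to zero in $\Delta^\flat$ exactly when $\psi_{\pi^{-1}}v=0$. It remains to show that $\psi_{\pi^{-1}}\psi_\pi=\pm E_{\mathbf i}$ on $K$.

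Pass from $\mathbf j$ to $\mathbf i$ by moving the free letters leftwards, in their order in $\mathbf i$. This gives a reduced factorization of $\pi$ into moves through admissible words. Each move takes one letter, of colour $c$ and with dot $x$, past a free letter of larger colour or past a whole $\mathbf w_t$. A move of the first kind followed by its reverse gives $Q_{cc'}$. We claim that a move of the second kind followed by its reverse gives $\pm x$ if $c=c_t$, and $\pm1$ otherwise.

*Step 3: crossing a rectangle.* By Step 1 we may compute in $C_t\circ\mathbb C[x]$. If $c\le c_t$, the colour $c$ does not occur in $\mathbf w_t$. The double crossing is then a product of $Q$'s, and the claim follows.

Suppose $c_t<c\le m$, and put $l=c-c_t$. Then $\mathbf w_t$ contains the colours $c-1,c,c+1$ exactly $l-1,l,l+1$ times. Replace each crossing of equal colours by the intertwiner $\psi_ax_a-x_a\psi_a$. This element has square $1$, and dots slide through it exactly. The modified double crossing is therefore $\pm x^{2l}$.

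On the other hand, each half of it is $\pm x^l$ times the corresponding half of the original double crossing, plus terms with fewer crossings. Those terms vanish by the arguments of Steps 1 and 2. Cancelling $x^{2l}$ in $\mathbb C[x]$ proves the claim. ∎

Put $\theta=2^k$ in type B and $\theta=1$ in type C. By Lemma 3.1 there are $\dim K/\theta$ paths from $\lambda$ to $\mu$ with colours $\mathbf j$. So (1) and Propositions 3.2 and 3.3 give
$$\tau(\lambda,\mu,\mathbf i)=2^{d+\lceil n/2\rceil}\,\theta^{-1}\operatorname{rank}(E_{\mathbf i}\mid K).\tag{2}$$

## 4. Programs

Let $\mathrm{Fl}_N$ be the variety of complete flags $\mathcal F$ in $\mathbb C^N$. Its cohomology is
$$H=H_N=\mathbb C[y_1,\dots,y_N]/(\text{symmetric polynomials of positive degree}),$$
where $y_a=-c_1(\mathcal F_a/\mathcal F_{a-1})$ is given degree $1$. Let $\partial_l$ be the divided difference operators. A graded module has *width* $\le\delta$ if it lies in $\delta+1$ consecutive degrees.

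For an interval $J\subset[1,N]$, let $H^J$ be the subring invariant under permutations of $J$. For an $H$-module $M$ define
$$B_JM=H\otimes_{H^J}M,\qquad B_l=B_{\{l,l+1\}},\qquad Y_lM=y_1\cdots y_l\,M .$$
A *program* is a composite of these operations.

**Lemma 4.1.** Let $\sigma:\mathcal Z\hookrightarrow\mathcal X$ be an embedding of smooth projective fibre bundles over $S$. Assume that both cohomology rings are free over $H^*(S)$ by Leray–Hirsch, and that $\sigma^*$ is onto. Then for every $H^*(S)$-module $M$,
$$[\mathcal Z]\cdot\big(H^*(\mathcal X)\otimes_{H^*(S)}M\big)\cong H^*(\mathcal Z)\otimes_{H^*(S)}M .$$

*Proof.* Multiplication by $[\mathcal Z]$ is $\sigma_*\sigma^*$. Over $H^*(S)$ the surjection $\sigma^*$ splits, so its Poincaré dual $\sigma_*$ is a split injection. ∎

For example, let $D_J=\prod(y_a-y'_b)$, over all $a<b$ not both in $J$. This is the class of the pairs of flags with the same image in the partial flag variety with cohomology $H^J$. Hence
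$$D_J(H\otimes M)\cong B_JM.\tag{3}$$

Let $\mathrm{Fl}'$ be the variety of flags with dimensions $2,4,\dots,N$. Write its cohomology $H'\subset H$ in variables $z_a$. It consists of the polynomials symmetric in each pair $z_{2j-1},z_{2j}$. Let $H'$ act on $K_0$ by
$$z_a\mapsto x_a^2\quad\text{(type B)},\qquad z_{2j-1}+z_{2j}\mapsto0,\quad z_{2j-1}z_{2j}\mapsto-x_j\quad\text{(type C)}.$$
This is well defined, because fully symmetric polynomials map to central elements.

The class of the diagonal of $\mathrm{Fl}'$ is $D=\prod_{\lceil a/2\rceil<\lceil b/2\rceil}(z_a-y_b)$. For an $H$-module $M$ put
$$\rho(M)=\theta^{-1}\operatorname{rank}(D\mid K_0\otimes M).$$
The function $\rho$ is additive on direct sums.

**Proposition 4.2.** Given $N$ and a program $P$, one can find in polynomial time a triple with $\tau(\lambda,\mu,\mathbf i)=2^{d+\lceil n/2\rceil}\rho(PH)$.

*Proof.* Let $m-1$ be the number of operations $B_J$ in $P$. Start at colour $m$, and lower the colour by one at each $B_J$. Build an admissible word as follows.

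- For an operation $B_J$ leading from $c+1$ to $c$, let the $a$th letter $c$ precede the $b$th letter $c+1$ exactly when $a<b$ and $a,b$ are not both in $J$.
- Interleave colours $1$ and $0$ as $1100\,1100\cdots$ in type B, and as $110\,110\cdots$ in type C.
- For each $Y_l$ performed at colour $c$, insert a rectangle with $c_t=c$ directly after the $l$th free letter $c$. Number the rectangles from left to right.

The first two requirements can be met by inserting one colour at a time. Then $E_{\mathbf i}$ is, up to sign, the product of $D$, the $D_J$ and the monomials $y_1\cdots y_l$. We have $K_c\cong H$ for $c\geq1$. Take the images of these commuting factors in turn, from colour $m$ downwards, and use (3) and (2). ∎

Call a class $\alpha\in H$ of degree $\delta$ *accessible* by a program $P$ if
$$\rho(PM)=\operatorname{rank}(\alpha\mid M)\quad\text{for every graded }M\text{ of width}\le\delta .$$

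**Lemma 4.3.** If $\alpha$ is accessible by $P$, then $y_1\cdots y_l\,\alpha$ is accessible by $PY_l$, and $\partial_l\alpha$ is accessible by $PB_l$.

*Proof.* The first claim holds because $Y_l$ lowers the width by at least $l$.

For the second, let $M$ have width $\le\delta-1$. Then $B_lM=(1\otimes M)\oplus(y_l\otimes M)$ has width $\le\delta$. Write $\alpha=\alpha_0+y_l\partial_l\alpha$ with $\alpha_0$ symmetric in $y_l,y_{l+1}$. By degree, $\alpha$ kills $y_l\otimes M$ and $\alpha_0$ kills $M$. So $\alpha(1\otimes v)=y_l\otimes(\partial_l\alpha)v$, and the two ranks agree. ∎

Split $\mathbb C^N=E_1\oplus E_2\oplus\cdots$ into *blocks* of sizes $r_1,r_2,\dots$. This gives an embedding $\iota:\prod\mathrm{Fl}_{r_i}\to\mathrm{Fl}_N$. Put $A=\bigotimes H_{r_i}$. Then $\iota^*:H\to A$ is onto and $\iota_*$ is injective. The map $\iota_*\iota^*$ is multiplication by
$$\zeta=\prod_i(y_1\cdots y_{r_1+\dots+r_i})^{r_{i+1}} .$$
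Call $\alpha\in A$ *constructible* if $\iota_*\alpha$ is accessible.

The next lemma is the only place where the difference from type A is used.

**Lemma 4.4.** Let all blocks have size $4$, and let $p=y_1^2+y_2^2\in H_4$. Then $p\otimes\dots\otimes p$ is constructible.

*Proof.* Put $\delta=k(k-1)$, which is half the degree of $D$. We claim that on $K_0$:

- elements of $H'$ of degree greater than $\delta$ act as zero;
- an element $f$ of degree $\delta$ acts as $\varphi(f)\Theta$, for a functional $\varphi$ and a fixed operator $\Theta$ of rank $\theta$.

In type C we have $K_0=H^*(\mathrm{Fl}_k)$, and $\varphi$ is integration over $\mathrm{Fl}_k$.

In type B the crossings act on anticommuting variables by $\psi_a(x_a)=\psi_a(x_{a+1})=1$, $\psi_a(x_b)=0$ for other $b$, and $\psi_a(fg)=\psi_a(f)g+\bar s_a(f)\psi_a(g)$, where $\bar s_a(x_b)=-x_{s_a(b)}$ [EKL]. Put $K'=\psi_1\psi_3\cdots\psi_{N-1}K_0$. Since $H'$ commutes with the odd nilHecke algebra of each pair, the $H'$-module $K_0$ is the direct sum of the $2^k$ copies $x_1^{\epsilon_1}x_3^{\epsilon_2}\cdots K'$ of $K'$, where $\epsilon_j\in\{0,1\}$.

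Comparing graded dimensions, $K'$ lies in $x$-degrees $0,\dots,2\delta$ and its extreme components are lines. Let $v$ be the permutation reversing the order of the pairs. Since $\psi_v\psi_1\psi_3\cdots\psi_{N-1}=\pm\psi_{w_0}$, the operator $\psi_v$ is nonzero on the top line. So the claim holds with $\varphi(f)=\psi_v(f)$.

It follows that if $M$ has width $\le\delta$, then $D$ acts on $K_0\otimes M$ as $\Theta\otimes\xi$, where $\xi=(\varphi\otimes1)D$. Thus $\xi$ is accessible by the empty program. Since $D$ is the diagonal, $\int_{\mathrm{Fl}'}\xi f=\varphi(f)$.

Put $\omega=\prod_{0<j<N/4}(z_1\cdots z_{4j})^2$, and let $\varphi_4$ be the functional $\varphi$ for $N=4$. Extend both functionals by zero to other degrees. For $f_j\in H'$ in the variables of block $j$, we have, with a fixed sign,
$$\varphi\Big(\omega\prod_j f_j\Big)=\pm\prod_j\varphi_4(f_j).\tag{4}$$
In type C this holds because $\omega$ maps to the class of $(\mathbb P^1)^{k/2}\subset\mathrm{Fl}_k$.

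In type B write $\psi_v=\pm\psi_{v'}\prod\psi_{v_j}$, where $v_j$ swaps the two pairs in block $j$ and $v'$ reverses the blocks. Each $\psi_{v_j}$ commutes with $\omega$, and kills $f_j$ if $\deg f_j<2$. By total degree, only the case in which every $\deg f_j=2$ remains. Finally $\psi_{v'}(\omega)=\pm\psi_{w_0}(x_1^{N-1}\cdots x_{N-1})=\pm1$ by [EKL, §2.2]. This proves (4).

In type C, $\varphi_4(z_1z_2)=-1$ and $\varphi_4(z_1^2+z_2^2)=2$. In type B we apply $\psi_2,\psi_3,\psi_1,\psi_2$ in turn:
$$z_1z_2\mapsto z_1(x_2-x_3)\mapsto-z_1\mapsto x_2-x_1\mapsto1,$$
$$z_1^2+z_2^2\mapsto(z_2+z_3)(x_2-x_3)\mapsto(x_3-x_4)(x_2-x_3)-z_2-z_4\mapsto x_1-x_2-x_3+x_4\mapsto-2 .$$
In both types, therefore, $\varphi_4$ is up to sign the pairing with $p=\sigma_2-\sigma_{11}$ on $\mathrm{Gr}(2,4)$. By (4), $\omega\xi=\pm\iota_*(p\otimes\dots\otimes p)$. This class is accessible by Lemma 4.3. ∎

## 5. Operations on blocks

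The *variable* of a block is the class $y_1$ in its factor $H_{r_i}$. We regard $A$-modules as $H$-modules through $\iota^*$. Each operation below costs a number of program steps polynomial in $N$.

**Lemma 5.1.**

1. A program can permute the blocks of an $A$-module. Permuting blocks preserves constructibility.
2. Let $z,z'$ be the variables of two blocks. If $\alpha$ is constructible, so is $(z+z')\alpha$. If the block of $z$ has size $2$, a program takes any $A$-module $M$ to $(z+z')M$.

*Proof.* (1) It suffices to reverse the order of the first $l$ blocks. Take a reduced word $a_1,\dots,a_h$ for this permutation. Let $\mathcal X\to S=\prod\mathrm{Fl}_{r_i}$ be the Bott–Samelson tower. Its points are sequences $\mathcal F^0,\dots,\mathcal F^h$, where $\mathcal F^0\in\iota(S)$ and $\mathcal F^j$ differs from $\mathcal F^{j-1}$ only in dimension $a_j$. Then
$$B_{a_h}\cdots B_{a_1}M=H^*(\mathcal X)\otimes_AM,\qquad \partial_{a_h}\cdots\partial_{a_1}\iota_*\alpha=(\mathcal F^h)_*\alpha .$$

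The flag $\mathcal F^h$ determines a partial flag of type $(r_l,\dots,r_1)$ in $E_1\oplus\dots\oplus E_l$. Require this partial flag to be $E_l\subset E_l\oplus E_{l-1}\subset\cdots$. This point lies in the open Schubert cell for $\mathcal F^0$, over which the Bott–Samelson map is an isomorphism. So the condition cuts out a section $\sigma$ of $\mathcal X\to S$ transversally. Along $\sigma$, each $\mathcal F^j$ interleaves the given flags in the $E_i$, and $\mathcal F^h$ has the first $l$ blocks reversed.

The class of $\sigma$ is pulled back from a point class, so it is a product of monomials $y_1\cdots y_j$ in the variables of $\mathcal F^h$. Multiply by it. For modules, Lemma 4.1 gives $M$ with its blocks permuted. For classes, the projection formula gives the pushforward of the permuted $\alpha$, and Lemma 4.3 applies.

(2) Move the two blocks to the front and swap them as in (1), using a reduced word that begins $r_1,r_1-1,\dots,1$. At the last of these steps, replace $B_1$ by $B_1Y_1^2B_1$ and $\partial_1$ by $\partial_1y_1^2\partial_1$.

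This adds to $\mathcal X$ the choice of a line in $\mathcal F^{r_1}_2$, and multiplies by the square of its class $y$. Along $\sigma$, the plane $\mathcal F^{r_1}_2$ is the sum of the first lines of the two blocks. So $(y-z)(y-z')=0$ there, and $y^2$ pushes forward to $z+z'$. This proves the claim for classes.

For modules we obtain the image of $y^2$ on $M[y]/((y-z)(y-z'))$. If $z^2=0$, then $y^2=(z+z')(y-z)$, and the image is isomorphic to $(z+z')M$. ∎

By moving a block to the front, we can apply any $B_J$, $Y_l$, $\partial_l$ or monomial $y_1\cdots y_l$ inside that block. This gives four further operations on a block of size $r$ with variable $z$.

- *Splitting a class.* Multiplying by the appropriate $\zeta$ restricts the class to a finer decomposition of the block.
- *Extracting a coefficient.* If a class involves the block only through $z$, then $\partial_{r-1}\cdots\partial_1$ extracts the coefficient of $z^{r-1}$.
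- *Refreshing a module.* The operation $B_J$ for the whole block takes $M$ to $H_r\otimes M$, with the block acting on the first factor.
- *Forgetting a block.* Refreshing and then multiplying by the point class of $H_r$ gives $M$, with this block now acting trivially.

**Lemma 5.2.** If $\alpha\in A$ is constructible of degree $\delta$, there is a program $P$ with $\rho(PM)=\operatorname{rank}(\alpha\mid M)$ for every graded $A$-module $M$ of width $\le\delta$.

*Proof.* Reverse all the blocks. Then reverse them back as in Lemma 5.1(1), but omit the final multiplication by $\zeta$. This gives an accessible class $\tilde\alpha$ with $\iota_*\iota^*\tilde\alpha=\zeta\tilde\alpha=\iota_*\alpha$. Hence $\iota^*\tilde\alpha=\alpha$. ∎

## 6. Constructing polynomials

Start from Lemma 4.4, with $N$ large. We have $\partial_2p=y_2+y_3$. Splitting its block into two blocks of size $2$ turns this class into $z-z'$, where $z^2=z'^2=0$. Call such a factor a *sign*.

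Also $\partial_1\partial_2p=-1$, so any unwanted block can be split into blocks of size $1$ carrying a constant. A string of $r$ such blocks represents the point class of $H_r$, which $\partial_{w_0}$ takes to $1$.

We may therefore begin with any number of signs, together with blocks of any prescribed sizes carrying the class $1$. We pad with blocks of size $1$ so that $4$ divides $N$.

**Lemma 6.1.** Using one sign and one sufficiently large spare block, we can multiply a constructible class by any integer linear form in the variables of the other blocks.

*Proof.* Let the spare block have size $r$ and variable $w$. The coefficient of $w^{r-1}$ in $w^{r-l}\prod_{i=1}^l(w+z_i)$ is $\sum z_i$. Repetitions among the $z_i$ are allowed, so Lemma 5.1(2) gives every form with nonnegative coefficients.

For two such forms $\ell_+$ and $\ell_-$, the coefficient of $zz'$ in $(z-z')(z+\ell_+)(z'+\ell_-)$ is $\ell_+-\ell_-$. ∎

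*Proof of Theorem A(2).* With square-zero variables $z_j$, the permanent of $(a_{ij})$ is the coefficient of $\prod_j z_j$ in $\prod_i\sum_ja_{ij}z_j$. So it is a constructible class of degree $0$. Apply Lemma 5.2 to the trivial module $Y_1\cdots Y_{N-1}H$, and use Proposition 4.2. ∎

**Lemma 6.2.** Consider an acyclic directed graph with a source and a sink. Label each edge by a bounded integer multiple of a square-zero variable. Let $\alpha$ be the sum, over all source-to-sink paths, of the product of the labels. If all these paths have the same length, then $\alpha$ is constructible by a program computable in polynomial time.

*Proof.* Introduce square-zero variables $i_v$ for each vertex $v$ other than the source, and $o_v$ for each vertex other than the sink. Consider the coefficient of the product of all these new variables in
$$\prod_{v\text{ interior}}(1+i_vo_v)\prod_{e:v\to v'}\big(1+\operatorname{label}(e)\,o_vi_{v'}\big).$$
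A contributing set of edges leaves the source once and enters the sink once. At each interior vertex it is either absent, or enters once and leaves once. Since the graph is acyclic, the set is a path. So the coefficient is $\alpha$.

For square-zero variables,
$$1+2z_1z_2=(1+z_1-z_2)(1-z_1+z_2),\qquad 1+8z_1z_2z_3=\prod_{\substack{\epsilon_i=\pm1\\ \epsilon_1\epsilon_2\epsilon_3=1}}\Big(1+\sum_i\epsilon_iz_i\Big).$$
The second identity follows by taking logarithms. Rescale $z_1$ in these identities as needed. Then a nonzero multiple of $\alpha$ is a coefficient in a product of affine forms with bounded integer coefficients.

Homogenize these forms with a new variable $h$. As $\alpha$ is homogeneous, the coefficient becomes a multiple of $h^j\alpha$ for a known $j\geq 0$. Take $h$ to be the variable of a block of size $j+1$. Now apply Lemma 6.1 and extract coefficients. ∎

## 7. Isolating a large matrix

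Let $T=\mathbb C[t_1,\dots,t_4]/(t_i^2)$ be the algebra of four blocks of size $2$. Let $T^2$ be its component of degree two, and let $\int$ be the coefficient of $t_1t_2t_3t_4$. Take two more square-zero variables $u,v$, and put
$$a=t_1+t_2,\qquad b=t_3+t_4,\qquad \ell_1=u+v+a,\qquad \ell_2=u+2v+b.$$
For a $T$-module $M$ define the $T$-module
$$\Psi M=\ell_1\ell_2\cdot\big(M\otimes\mathbb C[u,v]/(u^2,v^2)\big).$$

**Lemma 7.1.** We have $\Psi\cong\mathrm{Id}\oplus\Omega$, where $\Omega$ lowers the width by at least $2$. For $Z$ as in Theorem A, there are $\alpha_{lj}\in T^2$ with bounded integer coefficients such that $\alpha=\sum_l\alpha_{l1}\otimes\dots\otimes\alpha_{ls}$ satisfies
$$\operatorname{rank}\big(\alpha\mid(\Omega T)^{\otimes s}\big)=\operatorname{rank}Z .$$

*Proof.* On $T[u,v]/(u^2,v^2)$, let $\langle f,g\rangle\in T$ be the coefficient of $uv$ in $\ell_1\ell_2fg$. Then $\Psi M$ is the image of the Gram matrix of this form acting on $M^4$. We have
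$$\ell_1\ell_2=3uv+(a+b)u+(2a+b)v+ab .$$
Since $\langle1,1\rangle=3$ is invertible, the vector $1$ splits off the identity functor.

Its orthogonal complement has basis
$$u'=u-\tfrac13(2a+b),\qquad v'=v-\tfrac13(a+b),\qquad uv-\tfrac13ab .$$
Let $\Omega M$ be the image of the Gram matrix of this basis acting on $M^3$. The basis vectors have positive degree, and the form preserves degree. So if $M$ lies in degrees $[i,j]$, then $\Omega M$ lies in degrees $[i+1,j-1]$.

In particular $\Omega T$ lies in degrees $1,2,3$. It carries the nondegenerate form $\int\langle\ ,\ \rangle$, and its lowest component is spanned by $u',v'$. We compute
$$-3\langle u',u'\rangle=(2a+b)^2,\qquad-3\langle v',v'\rangle=(a+b)^2,\qquad-3\langle u',v'\rangle=2a^2+b^2 .$$
These are linearly independent, since their determinant with respect to $a^2,ab,b^2$ is $8$. Hence every symmetric $2\times2$ matrix is the matrix of $\int\beta\langle\ ,\ \rangle$ on $u',v'$ for some $\beta\in T^2$.

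Choose $\alpha_{lj}$ in this way for $Z_{lj}$, and clear a common denominator. The element $\alpha$ maps the lowest degree of $(\Omega T)^{\otimes s}$ to the highest, and kills all other degrees. Its matrix is a nonzero multiple of $Z$. ∎

We now recover $\Psi$ from programs by interpolation.

**Lemma 7.2.** For integers $e\ge0$ and $g\ge1$, a program of length polynomial in $N,e,g,s$ takes $H$ to a $T^{\otimes s}$-module $M_{e,g}$, with all other blocks acting trivially, and with the following property. For every additive function $\rho'$, the number $120^{-2egs}\rho'(M_{e,g})$ is a polynomial in $g$ of degree at most $4es$. Its value at $g=0$ is $\rho'((\Psi^eT)^{\otimes s})$.

*Proof.* Let $\ell=z_1+\dots+z_l$ be a sum of $l\le5$ square-zero variables, with repetitions allowed. Then $\ell^6=0$. For $\epsilon\in\{0,1\}$, define a program $\Gamma_\epsilon$ in three steps. First refresh a spare block of size $6$, with variable $w$. Then multiply by
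$$w^{5+\epsilon-l}\prod_i(w+z_i)=\sum_{j\le5}w^{5+\epsilon-j}\,\ell^j/j!\,.$$
Finally forget the spare block.

The ring $H_6$ is free of rank $120$ over $\mathbb C[w]/(w^6)$. So $\Gamma_\epsilon M$ consists of $120$ copies of the image on $M^6$ of the matrix
$$\big(\ell^{\epsilon+i+j}/(\epsilon+i+j)!\big)_{0\le i,j\le5},$$
where entries with exponent above $5$ are zero. The first three leading minors of the numerical coefficients are $1,-\frac12,-\frac1{144}$ for $\epsilon=0$. For $\epsilon=1$ they are $1,-\frac1{12},-\frac1{8640}$. Three steps of Gaussian elimination over $\mathbb C[\ell]$ leave a remainder divisible by $\ell^6$. Therefore
$$\Gamma_\epsilon M\cong\big(\ell^\epsilon M\oplus\ell^{\epsilon+2}M\oplus\ell^{\epsilon+4}M\big)^{\oplus120}.$$
In the split Grothendieck group it follows that
$$120^{-g}\,[\Gamma_1\Gamma_0^{g-1}M]=[\ell M]+g\,[\ell^3M]+\tbinom{g+1}2[\ell^5M].\tag{5}$$
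At $g=0$ the right side is $[\ell M]$.

Now produce the module $T^{\otimes s}$ from the trivial module by refreshing blocks. For each of its $s$ factors, perform the following $e$ times: refresh $u,v$; apply $\Gamma_1\Gamma_0^{g-1}$ for $\ell_1$ and then for $\ell_2$; forget $u,v$. Call the result $M_{e,g}$. Applying (5) a total of $2es$ times proves the lemma. ∎

*Proof of Theorem A(1).* Take $\alpha$ from Lemma 7.1. It is a sum of products of quadrics, so it is the path sum of a graph of polynomial size. By Lemma 6.2 it is constructible; we include the spare blocks needed in Lemma 7.2. Let $P$ be the program of Lemma 5.2, and put
$$\rho'(M)=\rho(PM),\qquad G(e)=\rho'\big((\Psi^eT)^{\otimes s}\big).$$
By Lemma 7.2, Lagrange interpolation and Proposition 4.2, each of $G(0),\dots,G(s)$ is a rational combination of values of $\tau$. These combinations are computable in polynomial time.

Since $T$ has width $4$, Lemma 7.1 gives
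$$\Psi^eT\cong T\oplus(\Omega T)^{\oplus e}\oplus(\Omega^2T)^{\oplus\binom e2}.$$
The three modules have widths at most $4,2,0$. Expand the $s$th tensor power. A term with $i$ factors $T$ and $j$ factors $\Omega^2T$ has width at most $2s+2(i-j)$. Its multiplicity is a polynomial in $e$ of degree $s-i+j$. There are three cases.

- If $i>j$, the multiplicity has degree less than $s$.
- If $i\le j$ and $j>0$, the width is at most $2s=\deg\alpha$. Also $\alpha$ acts as zero, since $T^2$ kills $\Omega^2T$. So $\rho'$ vanishes on the term.
- If $i=j=0$, the contribution is $e^s\operatorname{rank}Z$.

Thus $G$ is a polynomial of degree at most $s$, and its coefficient of $e^s$ is $\operatorname{rank}Z$. Hence
$$\operatorname{rank}Z=\frac1{s!}\sum_{e=0}^s(-1)^{s-e}\binom seG(e).\qquad∎$$

## 8. Complexity

*Proof of Theorem B.*

*Hardness.* Hearn and Demaine [HD] prove that the following problem is PSPACE-complete. We are given a graph of degree three with edge weights $1$ and $2$. An orientation is legal if the incoming weight at each vertex is at least $2$. Given two legal orientations $o,o'$, decide whether they are joined by single edge reversals through legal orientations.

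Identify orientations with bit strings. Join two strings if they differ in one edge and both satisfy the constraints at the ends of that edge. The connected component of $o$ is then its set of reachable legal orientations.

Let $P_0,P_1$ be the coordinate projections of $\mathbb C^2$, and let $S$ be the swap matrix. Whether an edge may be reversed depends on at most four neighbouring edges. For each edge and each permitted state of its neighbours, form a tensor product with $1-S$ at the edge, the appropriate $P_0$ or $P_1$ at each neighbour, and $1$ elsewhere. The common kernel of these operators consists of the functions constant on components.

Add to this list the coordinate projection onto $o$. Then $o'$ is reachable exactly when also adding the projection onto $o'$ leaves the common kernel unchanged.

For either list $\Lambda_1,\dots,\Lambda_h$, put
$$Z=\sum_l P_0^{\otimes(l-1)}\otimes S\otimes P_0^{\otimes(h-l)}\otimes\Lambda_l .$$
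The nonzero blocks of $Z$ form the column $(\Lambda_l)_l$ and its transpose. So $\operatorname{rank}Z$ is twice the codimension of the common kernel. By Theorem A we obtain, in polynomial time, an integer combination of values of $\tau$ that is zero if $o'$ is reachable and positive otherwise. Thus $\tau$ is PSPACE-hard.

*The other functions.* Write $\operatorname{ch}L(\lambda)=\sum_\nu\gamma(\lambda,\nu)\operatorname{ch}M(\nu)$. By (1),
$$\tau(\lambda,\mu,\mathbf i)=2^d\sum_\nu\gamma(\lambda,\nu)\dim\mathfrak u(\nu)\cdot\#\{\text{paths from }\nu\text{ to }\mu\text{ with colours }\mathbf i\}.\tag{6}$$
The matrices $\gamma$ and $[M(\lambda):L(\nu)]$ are unitriangular and mutually inverse. So each entry of one is an alternating sum, over chains, of products of entries of the other. The chains have length at most the height of $\lambda-\nu$. Also, $\gamma(\lambda,\nu)\dim\mathfrak u(\nu)$ is the coefficient of $e^\nu$ in
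$$\operatorname{ch}L(\lambda)\prod_{\beta>0}\frac{1-e^{-\beta}}{1+e^{-\beta}} .$$

For each choice of $f$, these formulas express $\tau$ through exponentially long sums of polynomially long products of values of $f$. So $\tau\in\mathrm{GapP}^f$, and $\tau\in\mathrm{GapP}$ if $f\in\mathrm{GapP}$. The integer combination above then gives $\mathrm{PSPACE}\subseteq\mathrm{PP}^f$ and part (3).

*Upper bound.* Let $W$ be the quotient of $U(\mathfrak h)$ by the elements $e_{rr}-\lambda_r$, and by those $f_{rr}$ with $\lambda_r=0$. This Clifford algebra is a sum of a known number $\kappa$ of copies of $\mathfrak u(\lambda)$.

Consider the following matrix. A column is indexed by a basis monomial of $W$ and a word of weight $\nu-\lambda$ in the simple lowering operators. A row is indexed by a word of weight $\lambda-\nu$ in the simple raising operators and a coordinate on $W$. The entry is the resulting matrix coefficient in $\operatorname{Ind}W$. The rank of this matrix is $\kappa\dim L(\lambda)_\nu$.

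The matrix is rational and of exponential size. Each entry can be computed in polynomial space from the commutation relations. Rank is computable in space polylogarithmic in the size of the matrix [Mu]. So $\dim L(\lambda)_\nu$ is computable in polynomial space. By the formulas above, so are the other functions. ∎

*Proof of Theorem C.* The ranks used above are dimensions of word spaces of $\Delta^\flat$, which is the simple head of the product of segment modules $\widetilde\Delta$. This settles types B and C.

For type A over $\mathbb F_p$, omit the colour $0$ and the special segments, and put $\rho(M)=\dim M$. The equality $\widetilde\Delta^\flat=\Delta^\flat$, Proposition 3.3, Lemmas 4.1 and 4.3, and §5 hold over any field. The word constructed in Proposition 4.2 gives $\dim e(\mathbf i)\Delta^\flat=\rho(PH)$.

The class $1$ is accessible by the empty program, so $1\in A$ is constructible. Lemma 6.1 needs no signs, because $-1=p-1$. Sections 6 and 7 invert only $2$, $3$ and $5$ in the ground field. The interpolation concerns dimensions and takes place in $\mathbb Q$. The rank computation for $Z$ above holds over any field. ∎

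Finally, we make precise which formulas Theorem B excludes. The argument is the usual unrolling of the Kazhdan–Lusztig recursion; compare [Bre].

**Proposition 8.1.** Let $\overline{v_y}=v_y+\sum_{x<y}r_{xy}(q)v_x$ be a bar involution indexed by a poset of strings. Suppose that the following are polynomially bounded in the lengths of $x$ and $y$: the lengths of strings in $[x,y]$, the lengths of chains in $[x,y]$, and the absolute values of the exponents in $r_{xy}$. Suppose also that the coefficients of $r_{xy}$ are in GapP. Then the coefficients of the canonical and dual canonical bases are in GapP, and so are their values at $q=\pm1$.

*Proof.* The canonical basis coefficients satisfy $p_{yy}=1$ and
$$p_{xy}=\Big[\sum_{x<z\le y}r_{xz}\,\overline{p_{zy}}\Big]_{>0}\qquad(x<y),$$
where the bracket retains the positive powers of $q$. Iterating expresses each coefficient as a sum, over chains and sequences of exponents, of polynomially long products of coefficients of the $r$'s. For the dual canonical basis, retain the negative powers instead. ∎

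This covers the Kazhdan–Lusztig polynomials of symmetric groups. It also covers the tensor-space bases of [Br, CKW], whose bar involutions are products of explicit two-factor matrices.

**Corollary 8.2.** Unless $\mathrm{PSPACE}=\mathrm{PP}$, no basis satisfying the hypotheses of Proposition 8.1 gives the irreducible characters of $\mathfrak q(n)$ for all $n$ and all integer weights. The same holds for half-integer weights.
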